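\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\def\ve{\varepsilon}
\def\Z{{\mathbb{Z}}}
\def\HH{{\mathbb{H}}}
\def\calc{{\mathcal{C}}}
\def\proof{\noindent{\bf Proof.}~}
\def\qed{{\hfill$\square$\medskip}}

\newtheorem{theoremsec}{Theorem}[section]
\newtheorem{lemmasec}[theoremsec]{Lemma}
\newtheorem{defsec}[theoremsec]{Definition}
\newtheorem{examplesec}[theoremsec]{Example}

\title{A lower bound for algebraic entropy in negative curvature
depending only on the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We bound from below the algebraic entropy of a finitely generated
nonelementary discrete group of isometries of a Hadamard manifold of curvature
at most $-1$, using only an upper bound for its critical exponent. No pinching,
dimension bound or geometric finiteness is needed. The result holds in all
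geodesic Gromov hyperbolic spaces and comes with a Margulis lemma and a uniform
Tits alternative.
\end{abstract}

\section{Introduction}

Let $S$ be a finite generating set of a group $\Gamma$ and let $B_S(k)$ be the
set of elements of word length at most $k$. Put
\[
\omega(\Gamma,S)=\lim_{k\to\infty}(\#B_S(k))^{1/k},\qquad
\omega(\Gamma)=\inf_S\omega(\Gamma,S).
\]
The number $\ln\omega(\Gamma)$ is the {\sf algebraic entropy} of $\Gamma$. It is
positive if there is an $N$ such that, for every $S$, the ball $B_S(N)$ contains
free generators of a free semigroup of rank two (the {\sf UFS-property}) or of a
free group of rank two (the {\sf UFG-property}).

Alperin and Noskov \cite{AN} established the UFG-property for nonelementary
geometrically finite groups of isometries of pinched Hadamard manifolds, with
$N$ depending on the group. Later work, recalled below, made $N$ uniform under a
bound on the local geometry of the space or on the diameter of the quotient. We
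show that it is enough to bound the {\sf critical exponent}
\[
h(\Gamma)=\limsup_{R\to\infty}\frac1R\ln\#\{\gamma\in\Gamma:|\gamma x-x|\le R\}.
\]
Here $|x-y|$ is the distance in the space $X$ on which $\Gamma$ acts, and the
choice of $x\in X$ does not matter.

\begin{theoremsec}\label{main}
For every $H\ge0$ there is an integer $N=N(H)$ with the following property. Let
$X$ be a Hadamard manifold of any dimension with sectional curvature at most
$-1$. Let $\Gamma$ be a nonelementary discrete group of isometries of $X$ with
$h(\Gamma)\le H$, generated by a finite set $S$.

1) Two elements of $B_S(N)$ freely generate a free semigroup. Hence
$\omega(\Gamma)\ge2^{1/N}$.

2) If $\Gamma$ is torsion free, then $B_S(N)$ contains a basis of a free group
of rank $\#S$. Hence $\omega(\Gamma,S)\ge(2\,\#S-1)^{1/N}$.

3) With or without torsion, $B_S(N')$ contains a basis of a free group of rank
two, where $N'$ depends only on $H$ and $\dim X$.
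\end{theoremsec}

If $X$ has dimension $n$ and curvature in $[-\kappa^2,-1]$, volume comparison
gives $h(\Gamma)\le(n-1)\kappa$. So Theorem \ref{main} contains the theorem of
\cite{AN}. For Kleinian groups in $\HH^n$ it gives an entropy bound that does
not involve $n$. The dimension cannot be removed from 3), even in constant
curvature (Example \ref{example}).

Apart from the treatment of torsion in 3), the proof uses only coarse geometry.
In the next two statements $X$ is any geodesic $\delta$-hyperbolic space,
$\delta>0$, not necessarily locally compact, and $\Gamma$ acts on $X$ by
isometries with $\delta\,h(\Gamma)\le H$.

\begin{theoremsec}\label{general}
If $\Gamma$ is finitely generated and not virtually nilpotent, then assertions
1) and 2) of Theorem \ref{main} hold, with $N$ depending only on $H$. If
moreover the finite subgroups of $\Gamma$ have order at most $Q$, then assertion
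3) holds with $N'$ depending only on $H$ and $Q$.
\end{theoremsec}

Both theorems rest on the following Margulis lemma.

\begin{theoremsec}\label{margulis}
1) For every $r>0$ there is an integer $D=D(H,r)$ such that, for each $x\in X$,
the set $\{\gamma\in\Gamma:|\gamma x-x|\le r\delta\}$ is covered by $D$ left
cosets of a virtually nilpotent subgroup of $\Gamma$.

2) There is $\ve=\ve(H)>0$ such that, for each $x\in X$, the elements moving $x$
by at most $\ve\delta$ generate a virtually nilpotent group.
\end{theoremsec}

Here is the idea of the proof. As in \cite{BGT,BF,BCGS}, we get a Margulis lemma
by producing an approximate subgroup and applying the structure theorem of
Breuillard, Green and Tao. In those papers the approximate subgroup consists of
the elements which move one point a bounded distance, and its doubling comes
from packing or from cocompactness. We have neither. The new step is the
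alternative in Lemma \ref{doubling}. If a finite set of isometries moves every
direction at a base point by a definite amount, a shadow argument gives doubling
at that point. If it does not, it nearly preserves a long segment, and we use the
elements which move {\it two} points of this segment a bounded distance.
Part 1) of Theorem \ref{margulis} also takes over the role of the neutered space
of \cite{AN} in separating axes.

We turn to earlier results. Koubi \cite{koubi} proved the UFG-property for
nonelementary hyperbolic groups. Besson, Courtois and Gallot \cite{BCG} bounded
the entropy of all finitely generated nonelementary discrete groups of a pinched
Hadamard manifold in terms of $n$ and $\kappa$. This was extended as follows.

\begin{theoremsec}{\rm (Breuillard--Fujiwara \cite[Theorem 1.13]{BF})}
Suppose that each ball of radius $2\delta$ in a geodesic $\delta$-hyperbolic
space is covered by $P$ balls of radius $\delta$. Then a finitely generated
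discrete group of isometries is virtually nilpotent or has the UFS-property with
$N=N(P)$.
\end{theoremsec}

This hypothesis implies $\delta\,h(\Gamma)\le\ln P$, so the statement is a
special case of Theorem \ref{general}. Uniform free subgroups were found by Dey,
Kapovich and Liu \cite{DKL} in pinched manifolds, and by Cavallucci and
Sambusetti \cite{CS} for torsion free groups acting on packed hyperbolic spaces
with a convex bicombing. These authors can also prescribe one free generator up
to a power, which we do not do. The recent uniform Schottky sets of Fujiwara and
Tanaka \cite{FT} in Hadamard manifolds again depend on $n$ and $\kappa$.

The idea of replacing the lower curvature bound by an upper bound on orbit
growth is taken from Besson, Courtois, Gallot and Sambusetti \cite{BCGS}, the
work closest to ours. They obtain Margulis lemmas and entropy bounds when, in
addition, the diameter of $\Gamma\backslash X$ is bounded above or the
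translation lengths in some action are bounded below. The passage to
noncocompact actions in \cite{CS} was made at the price of a packing condition.
Theorems \ref{general} and \ref{margulis} need none of these extra hypotheses.

Some condition on the action is necessary, since Sauer and Schesler \cite{SS}
have constructed an acylindrically hyperbolic group with zero algebraic entropy.
We do not decide whether the entropy bound must depend on $H$. Removing $H$ from
the entropy bound of Theorem \ref{general} would give a common bound for all
nonelementary hyperbolic groups. Our constants are not explicit, because those
of \cite{BGT} are not.

\section{Segments and shadows in $\delta$-hyperbolic spaces}

The Gromov product is $(x\cdot y)_w=\frac12(|x-w|+|y-w|-|x-y|)$. It is
$1$-Lipschitz in each of the three points and satisfies
\[
|x-w|-|x-y|\le(x\cdot y)_w\le|x-w|,\qquad
(x\cdot y)_w+(w\cdot y)_x=|x-w|.
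\]
A space is {\sf $\delta$-hyperbolic} if
$(x\cdot y)_w\ge\min\{(x\cdot z)_w,(z\cdot y)_w\}-\delta$ for all $x,y,z,w$.
Dividing the metric by $\delta$ multiplies critical exponents by $\delta$. So
{\it from now on $X$ is a geodesic space and $\delta=1$}, that is,
\begin{equation}\label{hyp}
(x\cdot y)_w\ge\min\{(x\cdot z)_w,(z\cdot y)_w\}-1.
\end{equation}
An equivalent form is
\begin{equation}\label{four}
|x-y|+|z-w|\le\max\{|x-z|+|y-w|,\ |x-w|+|y-z|\}+2.
\end{equation}
Two applications of (\ref{hyp}) show that for points $y_i\in[x,z_i]$, $i=1,2$,
\begin{equation}\label{thin}
|y_1-x|=|y_2-x|\le(z_1\cdot z_2)_x\quad\Longrightarrow\quad|y_1-y_2|\le4.
\end{equation}
A general reference is \cite{CDP}. The three lemmas of this section are versions
of standard facts, with the constants we need. For the first one compare
\cite{delzant}.

\begin{lemmasec}\label{chain}{\sf (Chains)}
Let $C\ge0$ and $\lambda>2C+2$. Suppose that consecutive points of the sequence
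$x_0,\dots,x_k$ are at least $\lambda$ apart and that
$(x_{i-1}\cdot x_{i+1})_{x_i}\le C$ for $0<i<k$. Then
$|x_k-x_0|\ge k(\lambda-2C-2)$.
\end{lemmasec}

\proof We show by induction that $(x_0\cdot x_{i+1})_{x_i}\le C+1$. This is
clear for $i=0$. If it holds for $i-1$, then
$(x_0\cdot x_{i-1})_{x_i}\ge\lambda-C-1>C+1$, and (\ref{hyp}) applied to
$(x_{i-1}\cdot x_{i+1})_{x_i}\le C$ gives it for $i$. Hence
$|x_{i+1}-x_0|\ge|x_i-x_0|+\lambda-2C-2$.
\qed

The {\sf shadow} of $v$ seen from $z$ is
$O_c(z,v)=\{w\in X:(z\cdot w)_v\le c\}$.

\begin{lemmasec}\label{shadows}{\sf (Overlap of shadows)}
Let $v_1,\dots,v_k$ lie in a ball of radius $R$ and be pairwise more than $2c+3$
apart. Then, for any $z$, each point of $X$ belongs to at most $2R+1$ of the
shadows $O_c(z,v_i)$.
\end{lemmasec}

\proof Put $d_i=|z-v_i|$. If $w\in O_c(z,v_i)$, then $(w\cdot v_i)_z\ge d_i-c$.
So if $w$ lies in the shadows of $v_i$ and $v_j$, $i\ne j$, then
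$(v_i\cdot v_j)_z\ge\min\{d_i,d_j\}-c-1$. This means
$|v_i-v_j|\le|d_i-d_j|+2c+2$, whence $|d_i-d_j|>1$. All the $d_i$ lie in an
interval of length $2R$.
\qed

Given a geodesic segment $[a,b]$ of length $T$, a point $w$ and an isometry $f$,
put
\[
\pi(w)=(w\cdot b)_a,\qquad\tau(f)=|fb-a|-T.
\]
Roughly, $\pi(w)$ is the position of the projection of $w$ to the segment, and
$\tau(f)$ is the amount by which $f$ slides the segment towards $b$.

\begin{lemmasec}\label{slide}{\sf (Sliding along a segment)}

1) If $\pi(w)\ge|fa-a|$, then $\bigl||fw-a|-|w-a|-\tau(f)\bigr|\le2$.

2) If $y\in[a,b]$ and $|y-a|\ge|fa-a|$, then $|fy-y|\le|fb-b|+4$.

\noindent Suppose further that $f$ moves $a$ and $b$ by at most $R$, where
$2R\le T$.

3) The midpoint $y$ of $[a,b]$ satisfies
$|fy-y|\le\max\{\tau(f),\tau(f^{-1})\}+4$.

4) If $\pi(w)\ge R$, then $\pi(fw)\ge\min\{\pi(w)+\tau(f)-1,\ T-R\}-1$.

5) If $f'$ also moves $a$ and $b$ by at most $R$, then
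$|\tau(ff')-\tau(f)-\tau(f')|\le2$.
\end{lemmasec}

\proof 1) For every $z$ we have
\[
|z-a|-|z-fa|=|a-fa|-2(a\cdot z)_{fa}.
\]
The left side is $|fw-a|-|w-a|$ for $z=fw$ and is $\tau(f)$ for $z=fb$. Both
$(a\cdot fw)_{fa}$ and $(a\cdot fb)_{fa}$ are at most
$|a-fa|\le\pi(w)=(fw\cdot fb)_{fa}$. By (\ref{hyp}) they differ by at most $1$.

2) For $y\in[a,b]$, inequality (\ref{four}) applied to $fy,y,a,b$ gives
\begin{equation}\label{disp}
|fy-y|\le\max\{|fy-a|-|y-a|,\ |fy-b|-|y-b|\}+2.
\end{equation}
Since $\pi(y)=|y-a|$, the first term is at most $\tau(f)+2\le|fb-b|+2$ by 1).
The second is at most $|fb-b|$ by the triangle inequality.

3) The first term in (\ref{disp}) is again at most $\tau(f)+2$. By 1) for the
reversed segment, the second is at most $|fa-b|-T+2=\tau(f^{-1})+2$.

4) By 1),
\[
2(fw\cdot fb)_a=|fw-a|+|fb-a|-|w-b|\ge2\pi(w)+2\tau(f)-2.
\]
Also $(fb\cdot b)_a\ge T-R$. Now use (\ref{hyp}).

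5) Apply 1) to $w=f'b$, for which $\pi(w)\ge T-R\ge R$.
\qed

\section{Groups of isometries with finite critical exponent}

From now on $\Gamma$ acts on $X$ by isometries and $h(\Gamma)\le H$. In
particular the action is {\sf proper}: only finitely many elements move a given
point by at most a given amount. Put $\alpha=H+1$. For $o\in X$ the terms of the
Poincar\'e series define a finite measure on all subsets of $X$,
\[
\mu_o(Z)=\sum_{\gamma\in\Gamma,\ \gamma o\in Z}e^{-\alpha|\gamma o-o|}.
\]
By the triangle inequality,
\begin{equation}\label{quasi}
\mu_o(gZ)\ge e^{-\alpha|go-o|}\mu_o(Z)\qquad(g\in\Gamma,\ Z\subset X).
\end{equation}
We have no bound on the total mass of $\mu_o$, and none will be needed.

The hypothesis does not control packing or the size of the quotient. For
instance, let $\Z/p*\Z/p$, $p\ge3$, act on its Bass--Serre tree with edges of
length $\ln p$. The critical exponent is less than $1$ and the action is
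minimal, while the valence and the diameter of the quotient tend to infinity
with $p$.

The {\sf translation length} of $g$ is $\|g\|=\lim|g^kx-x|/k$. We have
$|g^kx-x|\ge|k|\,\|g\|$ for all $x$ and $k$. If $\|g\|>0$, then $g$ is
{\sf hyperbolic}. It then fixes exactly two points $g^\pm\in\partial X$, and
every finite $g$-invariant subset of $\partial X$ is contained in $\{g^+,g^-\}$.
We write $E(g)$ for the stabilizer of this pair in $\Gamma$, and $\Lambda G$ for
the limit set of a subgroup $G$. The next lemma is well known and uses only
properness.

\begin{lemmasec}\label{elementary}
1) If $g\in\Gamma$ is hyperbolic, then $E(g)$ is virtually cyclic and contains
every element of $\Gamma$ that fixes $g^+$ or $g^-$.

2) If $G\le\Gamma$ is infinite and virtually nilpotent, then $\Lambda G$ has one
or two points, and $\Lambda F=\Lambda G$ for each infinite subgroup $F\le G$.
\end{lemmasec}

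\proof 1) The first assertion is \cite[Lemma 6.5]{DGO}, whose WPD hypothesis
follows from properness. If $u$ fixes $g^+$, the elements $g^{-j}ug^j$, $j\ge0$,
move a given point a bounded distance. Two of them coincide, so $u$ commutes
with a nontrivial power of $g$ and lies in $E(g)$. The case of $g^-$ is the same.

2) We use Gromov's classification of actions, see \cite[Section 3]{CCMT}. A
group with unbounded orbits has nonempty limit set. If it has no hyperbolic
element, the limit set is one point, and our assertion follows. Suppose that $G$
contains a hyperbolic element $g$. It has no free subgroup of rank two, so any
two of its hyperbolic elements share a fixed point. By 1), $G\le E(g)$. Then
every infinite subgroup of $G$ contains a nontrivial power of $g$ and has limit
set $\{g^+,g^-\}$.
\qed

For a finite set $U\subset\Gamma$ put
\[
|U|_x=\max_{u\in U}|ux-x|,\qquad L(U)=\inf_{x\in X}|U|_x.
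\]
We call $U$ {\sf symmetric} if $U=U^{-1}$ and $1\in U$, and we write $U^k$ for
the set of products of $k$ elements of $U$. Clearly $|U^k|_x\le k|U|_x$.

The next lemma uses the familiar exponential distortion of parabolic groups;
compare \cite{DY}.

\begin{lemmasec}\label{parabolic}
If $U\subset\Gamma$ is finite and symmetric and $L(U^k)<10$ for all $k$, then
$\langle U\rangle$ is virtually nilpotent.
\end{lemmasec}

\proof Fix $x$ and put $R=\max\{|U|_x,15\}$. Given $J\ge1$, choose $b$ with
$|U^{2^J}|_b\le11$. Let $y_j\in[x,b]$ be at distance $\min\{2jR,|x-b|\}$ from
$x$. We claim that $|U^{2^j}|_{y_j}\le R$ for $0\le j\le J$.

This holds for $j=0$. If it holds for some $j<J$, then $U^{2^{j+1}}$ moves $y_j$
by at most $2R$ and $b$ by at most $11$. Either $y_{j+1}=b$, or
$|y_{j+1}-y_j|=2R$ and Lemma \ref{slide}, 2) applies to $[y_j,b]$. In both cases
$U^{2^{j+1}}$ moves $y_{j+1}$ by at most $15$. This proves the claim.

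It follows that $|U^{2^J}|_x\le(4J+1)R$, and so
$\#U^{2^J}\le\mu_x(X)e^{\alpha(4J+1)R}$ for all $J$. Thus $\langle U\rangle$ has
polynomial growth, and it is virtually nilpotent by Gromov's theorem
\cite{gromov}.
\qed

\section{Approximate subgroups}

A finite symmetric set $A$ in a group is a {\sf $K$-approximate subgroup} if
$A^2$ is covered by at most $K$ left translates of $A$.

\begin{theoremsec}\label{bgt}{\rm (Breuillard--Green--Tao
\cite[Theorem 1.6]{BGT})}
A $K$-approximate subgroup of any group is covered by a number of left cosets of
a virtually nilpotent subgroup that is bounded in terms of $K$ alone.
\end{theoremsec}

The following lemma is the main step of the paper. Its first case is a
quantitative form of the shadow lemma of Sullivan \cite{sullivan} and Coornaert
\cite{coornaert}. The second case treats the situation in which that argument
gives no uniform constant.

\begin{lemmasec}\label{doubling}{\sf (Doubling at one point or at two)}
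Let $U\subset\Gamma$ be finite and symmetric. Suppose that $L(U)\ge10$ and that
$|U|_x\le r$ for some $x\in X$. Then $U$ is contained in a $K$-approximate
subgroup of $\Gamma$, where $K$ depends only on $H$ and $r$.
\end{lemmasec}

\proof Put $\rho=r+10$, so that $\rho\ge20$.

\medskip
Case 1): {\it For every $z\in X$ there is $u\in U$ with $(z\cdot uz)_x<12\rho$.}

Put $c=12\rho+r+1$ and $\mu=\mu_x$. Given $z$, take such a $u$ and let
$V=X\setminus O_c(z,x)$. A point $w\in V\cap uV$ would satisfy $(z\cdot w)_x>c$
and $(uz\cdot w)_x>c-r$, and (\ref{hyp}) would give $(z\cdot uz)_x>12\rho$.
Therefore $uV\subset O_c(z,x)$. By (\ref{quasi}) we get
$\mu(V)\le e^{\alpha r}\mu(O_c(z,x))$, that is,
\begin{equation}\label{mass}
\mu(O_c(z,x))\ge\frac{\mu(X)}{1+e^{\alpha r}}\qquad\mbox{for all }z\in X.
\end{equation}

Put $R=2c+3$ and $A=\{\gamma\in\Gamma:|\gamma x-x|\le R\}$. This is a finite
symmetric set containing $U$. Choose a maximal family
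$\gamma_1,\dots,\gamma_k\in A^2$ for which the points $\gamma_ix$ are pairwise
more than $R$ apart. By maximality $A^2\subset\bigcup\gamma_iA$. By
(\ref{quasi}) and (\ref{mass}), each shadow
$O_c(x,\gamma_ix)=\gamma_iO_c(\gamma_i^{-1}x,x)$ has measure at least
$e^{-2\alpha R}\mu(X)/(1+e^{\alpha r})$. By Lemma \ref{shadows} no point lies in
more than $4R+1$ of these shadows. Hence
\[
k\le(4R+1)e^{2\alpha R}(1+e^{\alpha r}).
\]

\medskip
Case 2): {\it There is $z\in X$ with $(z\cdot uz)_x\ge12\rho$ for all $u\in U$.}

Taking $u=1$ shows that $|z-x|\ge12\rho$. Let $b\in[x,z]$ be at distance
$d=12\rho$ from $x$. We first estimate $|U|_b$. Let $u\in U$ and $d'=|ub-x|$, so
that $|d-d'|\le r$. We have $(ux\cdot uz)_{ub}=0$ and
$(ux\cdot x)_{ub}\ge d-r>1$. By (\ref{hyp}), $(x\cdot uz)_{ub}\le1$, that is,
$(uz\cdot ub)_x\ge d'-1$. Applying (\ref{hyp}) twice to the points $b,z,uz,ub$
gives $(b\cdot ub)_x\ge\min\{d,d'\}-3$. Hence $|ub-b|\le r+6$.

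Let $p,q\in[x,b]$ be at distances $4\rho$ and $8\rho$ from $x$. By Lemma
\ref{slide}, 2), the set $U$ moves each of $x,p,q,b$ by at most $\rho$. So $U$
is contained in the finite symmetric set
\[
A=\{\gamma\in\Gamma:|\gamma p-p|\le\rho,\ |\gamma q-q|\le\rho\}.
\]

{\it Claim. If $\gamma_1,\dots,\gamma_k\in A^2$ and the points $\gamma_iq$ are
pairwise more than $7$ apart, then
$k\le k_0:=(4\rho+1)e^{\alpha(\rho^2+10\rho)}$.}

Let $\pi$ and $\tau$ refer to the segment $[p,b]$, which has length $8\rho$ and
midpoint $q$. Put $\mu=\mu_b$ and $Z_t=\{w\in X:\pi(w)\ge t\}$. The set
$Z=Z_{4\rho}$ contains $b$, so $\mu(Z)>0$.

As $L(U)\ge10$, some $f\in U$ moves $q$ by at least $10$. By Lemma \ref{slide},
3), we may assume that $\tau(f)\ge6$, replacing $f$ by $f^{-1}$ if necessary.
Lemma \ref{slide}, 4) then gives $fZ_t\subset Z_{t+4}$ for $\rho\le t\le4\rho$.
So $\mu(Z_t)\le e^{\alpha\rho}\mu(Z_{t+4})$ for these $t$. Starting from
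$t=2\rho-3$, we reach a value at least $4\rho$ in at most $\rho$ steps. Thus
\begin{equation}\label{push}
\mu(Z_{2\rho-3})\le e^{\alpha\rho^2}\mu(Z).
\end{equation}

Next we check that
\begin{equation}\label{incl}
\gamma Z\subset O_2(p,\gamma q)\subset Z_{2\rho-3}\qquad\mbox{for all }
\gamma\in A^2.
\end{equation}
Such a $\gamma$ moves $p$ and $q$ by at most $2\rho$. For $w\in Z$, inequality
(\ref{hyp}) gives $(w\cdot q)_p\ge4\rho-1$, and so
$(\gamma p\cdot\gamma w)_{\gamma q}=(p\cdot w)_q\le1$. Since
$(\gamma p\cdot p)_{\gamma q}\ge2\rho>2$, another use of (\ref{hyp}) gives
$(p\cdot\gamma w)_{\gamma q}\le2$. This is the first inclusion. If
$w\in O_2(p,\gamma q)$, then $(p\cdot w)_q\le2\rho+2$. Hence
$(w\cdot q)_p\ge2\rho-2$, and $\pi(w)\ge2\rho-3$ by (\ref{hyp}). This is the
second inclusion.

Each $\gamma_i$ moves $b$ by at most $10\rho$, so
$\mu(\gamma_iZ)\ge e^{-10\alpha\rho}\mu(Z)$. By (\ref{incl}) and Lemma
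\ref{shadows}, the sets $\gamma_iZ$ lie in $Z_{2\rho-3}$ and no point belongs to
more than $4\rho+1$ of them. With (\ref{push}) we obtain
\[
k\,e^{-10\alpha\rho}\mu(Z)\le(4\rho+1)e^{\alpha\rho^2}\mu(Z),
\]
which proves the claim.

By the claim, $A^2q$ is covered by at most $k_0$ balls of radius $7$. The same
argument with $q,p,x$ in place of $p,q,b$ shows that this is also true of
$A^2p$. So $A^2$ splits into at most $k_0^2$ classes such that any
$\gamma,\gamma'$ in one class satisfy $|\gamma p-\gamma'p|\le14$ and
$|\gamma q-\gamma'q|\le14$. As $14\le\rho$, this implies $\gamma'\in\gamma A$.
Thus $A$ is a $k_0^2$-approximate subgroup.
\qed

\section{The Margulis lemma and uniform hyperbolic elements}

\noindent{\bf Proof of Theorem \ref{margulis}, 1).} Let
$U=\{\gamma:|\gamma x-x|\le r\}$, a finite symmetric set. If $L(U^k)<10$ for all
$k$, then $U$ lies in a virtually nilpotent subgroup by Lemma \ref{parabolic}.
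Otherwise let $k\ge1$ be least with $L(U^k)\ge10$. If $k\ge2$, then
$U^k\subset(U^{k-1})^2$, so $L(U^k)\le2L(U^{k-1})<20$. In all cases there is a
point which $U^k$ moves by at most $\max\{r,20\}$. By Lemma \ref{doubling},
$U^k$ lies in a $K$-approximate subgroup, where $K$ depends on $H$ and $r$ but
not on $k$. Since $U\subset U^k$, Theorem \ref{bgt} completes the proof.
\qed

\begin{lemmasec}\label{escape}{\sf (Uniform escape)}
Let $S\subset\Gamma$ be finite and symmetric, and let $D=D(H,r)$. If
$|S^D|_x\le r$ for some $x$, then $\langle S\rangle$ is virtually nilpotent.
\end{lemmasec}

\proof The set $S^D$ is covered by $D$ left cosets of a virtually nilpotent
group $G$. Put $G_1=G\cap\langle S\rangle$. Each of the $D+1$ nested sets
$G_1\subset SG_1\subset\dots\subset S^DG_1$ is a union of at most $D$ cosets of
$G_1$. So $S^{j+1}G_1=S^jG_1$ for some $j$. Then $S^jG_1=\langle S\rangle$, and
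$G_1$ has finite index in $\langle S\rangle$.
\qed

Part 2) of Theorem \ref{margulis} follows, with $\ve=1/D(H,1)$.

We shall use two results of Breuillard and Fujiwara. They hold for arbitrary
isometries of a geodesic $1$-hyperbolic space.

\begin{lemmasec}\label{bf}{\rm (\cite[Theorem 1.4 and Proposition 11.1]{BF})}
There is an absolute constant $C_0\ge1$ with the following properties.

1) For every finite set $U$ of isometries there is $g\in U^2$ with
$\|g\|\ge2(L(U)-C_0)$.

2) If $\|g\|,\|g'\|>C_0$ and $g,g'$ have no common fixed point in $\partial X$,
then one of the four pairs $\{g^{\pm1},g'^{\pm1}\}$ freely generates a free
semigroup.
\end{lemmasec}

\begin{lemmasec}\label{short}{\sf (Short hyperbolic element)}
There is $N_0=N_0(H)$ such that, if $\Gamma$ is not virtually nilpotent and $S$
is a finite symmetric generating set, then there are $g\in S^{N_0}$ and $x\in X$
with
\[
\|g\|\ge58C_0,\qquad|gx-x|\le1.1\|g\|,\qquad|S^2|_x\le1.1\|g\|.
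\]
\end{lemmasec}

\proof Let $D=D(H,30C_0)$, $U=S^D$ and $L=L(U)$. By Lemma \ref{escape},
$L\ge30C_0$. Choose $x$ with $|U|_x\le L+1$ and $g\in U^2$ with
$\|g\|\ge2(L-C_0)\ge58C_0$. Then
$|U^2|_x\le2L+2\le2.2(L-C_0)\le1.1\|g\|$. Since $U^2$ contains $g$ and $S^2$, we
may take $N_0=2D$.
\qed

\section{Separation of axes}

To get free groups we need some control of torsion. The following condition is
modelled on the invariant $\nu$ of Coulon \cite{coulon}.

\begin{defsec}{\rm
The action satisfies condition $(T_\nu)$ if, whenever $t\in\Gamma$ is hyperbolic
and $u,\ tut^{-1},\dots,\ t^\nu ut^{-\nu}$ generate a finite subgroup of
$\Gamma$, we have $u\in E(t)$.}
\end{defsec}

\begin{lemmasec}\label{torsion}
Condition $(T_\nu)$ holds with $\nu=0$ if $\Gamma$ is torsion free, with $\nu=Q$
if the finite subgroups of $\Gamma$ have order at most $Q$, and with $\nu=n+1$
if $X$ is a Hadamard manifold of dimension $n$.
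\end{lemmasec}

\proof The first case is clear. Put $F_i=\langle t^jut^{-j}:0\le j\le i\rangle$,
so that $F_{i+1}=\langle F_i,tF_it^{-1}\rangle$, and suppose that $F_\nu$ is
finite.

In the second case $F_i=F_{i+1}$ for some $i<\nu$. Then $t$ normalizes the
finite group $F_i$. A nontrivial power of $t$ therefore commutes with $u$, and
$u\in E(t)$.

In the third case let $Y_i$ be the fixed point set of $F_i$, $i\le\nu$. These
sets form a decreasing sequence of nonempty connected complete totally geodesic
submanifolds. For some $i<\nu$ the manifolds $Y_i$ and $Y_{i+1}=Y_i\cap tY_i$
have equal dimension, and then $Y_i=Y_{i+1}=tY_i$. So $u$ fixes a
$\langle t\rangle$-orbit pointwise, and hence fixes $t^+$ and $t^-$.
\qed

Commutators of isometries that slide a long segment along itself have small
displacement on it. The usual separation argument, like that of
\cite[Section 6]{AN}, then bounds the number of elements of small displacement.
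Here only the number of cosets is bounded, and we make up for this with van der
Waerden's theorem. For pinched manifolds, a separation bound depending on $n$
and $\kappa$ is stated in \cite{FT} and attributed there to Breuillard and
Fujiwara.

\begin{lemmasec}\label{separation}{\sf (Separation of axes)}
Assume $(T_\nu)$. There is an integer $M=M(H,\nu)\ge1$ with the following
property. Suppose that $f,g\in\Gamma$ move each of two points $a,b$ by at most
$R>0$, that $|a-b|\ge MR$, and that $g$ is hyperbolic. Then $f\in E(g)$.
\end{lemmasec}

\proof Let $D=D(H,14)$. By van der Waerden's theorem there is $W$ such that
every colouring of $\{1,\dots,W\}$ with $D$ colours has a monochromatic
arithmetic progression with $\nu+3$ terms. Put $M=4W+4$ and
\[
c_j=fg^jf^{-1}g^{-j},\qquad1\le j\le W.
\]
Every subword of $c_j^{\pm1}$ moves $a$ and $b$ by at most
$(2W+2)R\le\frac12|a-b|$, so Lemma \ref{slide} applies to these elements on
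$[a,b]$. By part 5), $\tau(c_j^{\pm1})$ differs by at most $6$ from
\[
\bigl(\tau(f)+\tau(f^{-1})\bigr)+\bigl(\tau(g^j)+\tau(g^{-j})\bigr),
\]
and each bracket has absolute value at most $2$ because $\tau(1)=0$. So
$\tau(c_j^{\pm1})\le10$. By part 3), every $c_j$ moves the midpoint of $[a,b]$
by at most $14$.

By Theorem \ref{margulis} the $c_j$ lie in $D$ left cosets of a virtually
nilpotent group $G$. Hence there are $j,d\ge1$ such that
$c_j,c_{j+d},\dots,c_{j+(\nu+2)d}$ lie in one coset. Put $t=g^d$ and
$u=g^jc_dg^{-j}$. The identity $c_k^{-1}c_{k+d}=g^kc_dg^{-k}$ gives
\[
t^iut^{-i}\in G,\qquad0\le i\le\nu+1.
\]

We show that $u\in E(g)$. Let $F=\langle t^iut^{-i}:0\le i\le\nu\rangle$. If $F$
is finite, then $u\in E(t)=E(g)$ by $(T_\nu)$. Otherwise $F$ and $tFt^{-1}$ are
infinite subgroups of $G$. By Lemma \ref{elementary}, 2), the set $\Lambda G$ is
finite and nonempty, and
$t\Lambda G=t\Lambda F=\Lambda(tFt^{-1})=\Lambda G$. So
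$\Lambda G\subset\{g^+,g^-\}$. As $u$ preserves $\Lambda G$, Lemma
\ref{elementary}, 1) gives $u\in E(g)$ again.

It follows that $fg^df^{-1}=c_dg^d$ lies in $E(g)$. This element is hyperbolic
and preserves $\{g^+,g^-\}$, so its pair of fixed points $\{fg^+,fg^-\}$ is
$\{g^+,g^-\}$.
\qed

The next example shows that $N'$ in Theorem \ref{main} has to depend on the
dimension. It realizes a truncated lamplighter group as a Kleinian group. The
failure of uniform free subgroups for actions on trees is shown in
\cite[Proposition 12.2]{BF}.

\begin{examplesec}\label{example}
For each $k\ge1$ there is a nonelementary discrete group $\langle a_0,t\rangle$
of isometries of $\HH^{k+1}$, with critical exponent less than $1$, in which no
two words of length at most $k/4$ freely generate a free group.
\end{examplesec}

\proof Use the hyperboloid model, with an orthonormal basis consisting of a
point $o\in\HH^{k+1}$ and spacelike vectors $e_0,\dots,e_k$. Let $a_j$ be the
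reflection which changes the sign of $e_j$. For $\lambda>0$ define $t$ by
$te_j=e_{j+1}$ for $j<k$ and
\[
to=(\cosh\lambda)\,o+(\sinh\lambda)\,e_0,\qquad
te_k=(\sinh\lambda)\,o+(\cosh\lambda)\,e_0.
\]
Then $ta_jt^{-1}=a_{j+1}$ for $j<k$. These relations define an HNN extension of
$F=\langle a_0,\dots,a_k\rangle\cong(\Z/2)^{k+1}$, whose Bass--Serre tree is
$4$-regular. Map the vertices of the tree equivariantly to $\HH^{k+1}$, sending
the base vertex to $o$.

The four neighbours of the base vertex go to the points at distance $\lambda$
from $o$ in the directions $\pm e_0,\pm e_k$. These directions make angles at
least $\pi/2$, so the Gromov products at $o$ of distinct neighbours are at most
$\ln2$. Take $\lambda$ larger than a suitable absolute constant. By Lemma
\ref{chain}, rescaled, vertices at distance $j$ in the tree have images at least
$2j$ apart. So $\langle a_0,t\rangle$ is discrete and nonelementary, with
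critical exponent at most $\frac12\ln3$.

The commutator of two words of length at most $k/4$ has length at most $k$ and
exponent sum zero in $t$. It is thus a product of elements $t^ja_0t^{-j}$ with
$j$ in an interval of length at most $k$. So it lies in a conjugate of $F$ and
has order at most two.
\qed

\section{Free subgroups}

In this section $\Gamma$ is not virtually nilpotent and $S$ is a finite
symmetric generating set. We fix $g\in S^{N_0}$ and $x$ as in Lemma \ref{short}.
Since $E(g)$ is virtually cyclic, there is $s_0\in S\setminus E(g)$. Put
$g'=s_0gs_0^{-1}$. The pairs of fixed points of $g$ and $g'$ are different, and
hence disjoint by Lemma \ref{elementary}, 1).

\begin{lemmasec}\label{free}{\sf (Freeness of conjugates)}
Assume $(T_\nu)$ and put $m=16M$, where $M=M(H,\nu)$. Let $\calc$ be a subset of
$\{wgw^{-1}:w\in S^2\}$ whose elements have pairwise different pairs of fixed
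points. Then the elements $f^m$, $f\in\calc$, freely generate a free group.
\end{lemmasec}

\proof Put $\ell=\|g\|\ge58$. By Lemma \ref{short}, for $f\in\calc^{\pm1}$ and
$j\ge1$ we have
\begin{equation}\label{powers}
j\ell\le|f^jx-x|\le1.1j\ell+2.2\ell.
\end{equation}
We claim that
\begin{equation}\label{small}
(f_1^mx\cdot f_2^mx)_x\le m\ell/4\qquad\mbox{for distinct }
f_1,f_2\in\calc^{\pm1}.
\end{equation}

If $f_2=f_1^{-1}$, the product is $|f_1^mx-x|-\frac12|f_1^{2m}x-x|$. By
(\ref{powers}) this is at most $0.1m\ell+2.2\ell\le m\ell/4$.

Otherwise $f_1$ and $f_2$ have different pairs of fixed points. Suppose that
(\ref{small}) fails, and let $y_i\in[x,f_i^mx]$ be at distance $m\ell/4=4M\ell$
from $x$. By (\ref{thin}), $|y_1-y_2|\le4$. The element $f_i$ moves both ends of
$[x,f_i^mx]$ by at most $3.3\ell$. By Lemma \ref{slide}, 2) it moves $y_i$ by at
most $3.3\ell+4$. Hence $f_1$ and $f_2$ both move $x$ and $y_1$ by at most
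$3.3\ell+12\le4\ell$. Lemma \ref{separation} with $R=4\ell$ gives
$f_2\in E(f_1)$. Then the two pairs of fixed points coincide, a contradiction.
This proves (\ref{small}).

Let $z_1\cdots z_k$, $k\ge1$, be a reduced word in the elements $f^{\pm m}$, and
put $x_i=z_1\cdots z_ix$. Consecutive points are at least $m\ell$ apart, and
\[
(x_{i-1}\cdot x_{i+1})_{x_i}=(z_i^{-1}x\cdot z_{i+1}x)_x\le m\ell/4.
\]
Lemma \ref{chain} gives $x_k\ne x$, so the word is nontrivial in $\Gamma$.
\qed

For subgroups of a fixed hyperbolic group, growth bounds that increase with
$\#S$ are due to Arzhantseva and Lysenok \cite{AL}. The next lemma gives one
that depends only on $H$.

\begin{lemmasec}\label{rank}
If $\Gamma$ is torsion free and $m=16M(H,0)$, then $S^{3(mN_0+4)}$ contains a
basis of a free group of rank $\#S$.
\end{lemmasec}

\proof The groups $E(g)$ and $E(g')$ are torsion free and virtually cyclic,
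hence infinite cyclic. They intersect trivially, since a nontrivial common
element would be hyperbolic with two different pairs of fixed points.

If $wgw^{-1}$ and $w'gw'^{-1}$ have the same pair of fixed points, then
$w^{-1}w'\in E(g)$ commutes with $g$, and the two conjugates are equal. So by
Lemma \ref{free} the set $Y=\{wg^mw^{-1}:w\in S^2\}$ is a basis of a free group.
For $s\in S$ consider the two distinct elements
\[
y_s=sg^ms^{-1},\qquad y_s'=sg'^ms^{-1}
\]
of $Y$. If $(y_s,y_s')=(y_{\tilde s},y_{\tilde s}')$, then
$s^{-1}\tilde s\in E(g)\cap E(g')$, so $s=\tilde s$.

The words $yy'y^{-1}$, with $y\ne y'$ in $Y$, freely generate a free group,
because in a reduced product of them and their inverses no middle letter
cancels. Thus the elements $y_sy_s'y_s^{-1}$, $s\in S$, form the required basis.
\qed

\noindent{\bf Proof of Theorem \ref{general}.} Rescale so that $\delta=1$.
Replace $S$ by $S\cup S^{-1}\cup\{1\}$, which does not change word lengths and
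does not decrease $\#S$. The elements $g,g'$ above have length at most $N_0+2$,
translation length greater than $C_0$, and no common fixed point. So Lemma
\ref{bf}, 2) gives assertion 1). Lemma \ref{rank} gives assertion 2). The bounds
on $\omega$ follow by counting positive words, respectively reduced words, in
the free generators.

Under condition $(T_\nu)$, Lemma \ref{free} applied to $\calc=\{g,g'\}$ gives a
basis of a free group of rank two whose elements have length at most
\begin{equation}\label{bound}
16M(H,\nu)N_0(H)+2.
\end{equation}
By Lemma \ref{torsion} we may take $\nu=Q$, which gives assertion 3).
\qed

\noindent{\bf Proof of Theorem \ref{main}.} A Hadamard manifold with curvature
at most $-1$ is CAT$(-1)$, hence $\delta_0$-hyperbolic for an absolute constant
$\delta_0>0$. A finite group of isometries fixes a point of $X$. By Lemma
\ref{elementary}, 2), an infinite discrete virtually nilpotent group fixes a
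point of $\partial X$ or preserves a geodesic. So the nonelementary group
$\Gamma$ is not virtually nilpotent. Assertions 1) and 2) now follow from
Theorem \ref{general} with $\delta_0H$ in place of $H$. By Lemma \ref{torsion},
condition $(T_\nu)$ holds with $\nu=\dim X+1$, and (\ref{bound}), again with
$\delta_0H$ in place of $H$, gives assertion 3).
\qed

\end{document}
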